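\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Products of conjugacy classes]{Products of Conjugacy Classes and
Optimal Bounds in the Nikolov--Segal Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the true order of growth of the three functions in the theorems
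of Nikolov and Segal on generators and commutators in finite groups: one is
bounded, and the other two are linear in the number of generators of the
group. As a consequence, the Liebeck--Shalev bound for covering by a conjugacy
class extends to finite perfect groups.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

In \cite[Thms.~1.1--1.3]{NS12}, Nikolov and Segal proved three uniform results
on finite groups. From these they derived, among other things, that a compact
group has no infinite finitely generated abstract quotient, and a new solution
of Serre's problem on subgroups of finite index in profinite groups.

To recall the results, let $G$ be a finite $d$-generator group, $H$ a normal
subgroup and $Y=\{y_1,\ldots,y_r\}\subseteq G$. Let $G_0$ be the intersection
of the centralizers of the nonabelian simple chief factors of $G$. We write
$[H,y]$ for the \emph{set} of commutators $[x,y]$ with $x\in H$, and $X^{*f}$
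for the set of products of $f$ elements of $X$.
\begin{enumerate}[\rm(A)]
 \item If $H\le G_0$ and $G=H\langle Y\rangle=G'\langle Y\rangle$, then $G$ is
  generated by $f_0=O(rd^2)$ suitable $H$-conjugates of each $y_i$.
 \item If $Y=Y^{-1}$ generates $G$, then
  $[H,G]=([H,y_1]\cdots[H,y_r])^{*f_1}$ with $f_1=O(r^2d)$.
 \item If $Y=Y^{-1}$ and the hypotheses of (A) hold, then the same equality
  holds with exponent $f_2=O(r^6d^6)$.
\end{enumerate}
Statement (A) answered \cite[Problem~4.7.1]{Words}. Earlier versions are due to
Segal \cite{Se} for solvable groups and to Nikolov and Segal \cite{NS07} in
general. For nilpotent groups the exponent in (B) can be taken to be $1$, as
Stroud observed in 1966 (see \cite[\S1]{NS12}).

This leaves the problem of finding how $f_0$, $f_1$ and $f_2$ really grow. As
far as we know, the above bounds are the best in the literature, and even for
solvable groups it was not known whether $f_1$ has to grow at all. We solve
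this problem up to constant factors.

Our main result is about products of conjugacy classes. Write $g^H$ for the
set of $H$-conjugates of $g$. A \emph{segment} of a sequence is a block of
consecutive terms.

\begin{thm}   \label{thm:main}
 There is an absolute constant $c$ with the following property. Let $G$ be a
 finite group and $H$ a normal subgroup. If the sequence $g_1,\ldots,g_n$ can
 be cut into $c$ segments each of which generates $G$, then
 $$g_1^H\,g_2^H\cdots g_n^H=g_1g_2\cdots g_n\,[H,G].$$
 If $H$ is solvable, one can take $c=4$.
\end{thm}

It follows that $f_1$ is bounded, and that the symmetry of $Y$ is not needed:

\begin{cor}   \label{cor:comm}
 Let $G=\langle y_1,\ldots,y_r\rangle$ be a finite group and $H$ a normal
 subgroup. With $c$ as in Theorem~\ref{thm:main} we have
 $$[H,G]=\big([H,y_1]\cdots[H,y_r]\big)^{*c}.$$
\end{cor}

For (A) and (C) we can also weaken the hypotheses. If $W$ is a normal section
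of $G$ and $g\in G$, put
$$\|g\|_W=|W:C_W(g)|.$$
Call a sequence $y_1,\ldots,y_r$ in $G$ \emph{ample} if
$G=G'\langle y_1,\ldots,y_r\rangle$ and $\prod_i\|y_i\|_S\ge|S|$ for every
nonabelian simple chief factor $S$ of $G$. This condition depends only on the
conjugacy classes of the $y_i$, and it passes to quotients. It holds under the
hypotheses of (A), because then $\bigcap_iC_S(y_i)=C_S(G)=1$.

\begin{thm}   \label{thm:ample}
 There is an absolute constant $c'$ with the following property. Let $G$ be a
 finite $d$-generator group, $H$ a normal subgroup, and $y_1,\ldots,y_r$ an
 ample sequence with $G=H\langle y_1,\ldots,y_r\rangle$. If $f\ge c'd$, then:
 \begin{enumerate}[\rm(a)]
  \item $G=\langle y_i^{x_{ij}}\mid i\le r,\ j\le f\rangle$ for suitable
   $x_{ij}\in H$;
  \item $(y_1^H\cdots y_r^H)^{*f}=(y_1\cdots y_r)^f\,[H,G]$;
  \item $[H,G]=([H,y_1]\cdots[H,y_r])^{*f}$.
 \end{enumerate}
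\end{thm}

Thus $f_0$ and $f_2$ are $O(d)$, independently of $r$. Example~\ref{ex:solv}
shows that $f_0\ge d$ and $f_2\ge d/2$, so this is the right order of growth.

Liebeck and Shalev \cite{LS01} proved that a nontrivial conjugacy class $C$ of
a nonabelian finite simple group $S$ satisfies $C^{*k}=S$ for some
$k=O(\log|S|/\log|C|)$. Mar\'oti and Pyber \cite{MP} extended this to products
of different classes. For perfect groups we obtain the following, where (A)--(C)
would lead only to polynomial bounds.

\begin{cor}   \label{cor:perfect}
 There is an absolute constant $c''$ such that the following hold for every
 finite perfect $d$-generator group $G\ne1$.
 \begin{enumerate}[\rm(a)]
  \item If a normal subset $X$ contains $\alpha$ elements that generate $G$,
   then $X^{*k}=G$ for all $k\ge c''\alpha$.
  \item Let $C$ be a conjugacy class that generates $G$. Let $\lambda$ be the
   maximum of $\log|S|/\log|\bar C|$, where $S$ runs over the simple quotients
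   of $G$ and $\bar C$ is the image of $C$ in $S$. Then $C^{*k}=G$ for all
   $k\ge c''d\lambda$.
  \item For every prime $p$ there is a class $C$ of $p'$-elements with
   $C^{*k}=G$ for all $k\ge2c''d$.
 \end{enumerate}
\end{cor}

In (b) it is clearly necessary that $k\ge\lambda$. Example~\ref{ex:perf} shows
that $d\lambda$ is the correct order of magnitude in the worst case.

The case of solvable $H$ in Theorem~\ref{thm:main} is elementary. The general
case relies on the classification of finite simple groups, and we do not
obtain a numerical value for the constants there.

Our proof has features in common with the method by which Guralnick and Malle \cite{GM} find
semisimple elements with small fixed spaces. They pass to a minimal normal
subgroup and, if it is nonabelian, choose generators from suitable classes
with product $1$. Scott's Lemma \cite{Sc} then turns generation into an
inequality for fixed spaces. Such an inequality involves only the conjugacy
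classes of the generators, and so it survives when the generators are
conjugated independently of one another. Our argument uses this fact and runs in
the opposite direction. If the inequality holds with a constant factor to
spare, then a generating tuple with prescribed classes and prescribed product
lifts through a minimal noncentral normal subgroup.

The plan of lifting by comparing the number of solutions of an equation with
the number of non-generating tuples is that of \cite{Se,NS07}. What removes the
dependence on $r$ and $d$ is that Scott's quantity $\prod\|g_i\|_W$ controls
all three terms in the comparison: the order of the normal subgroup, the
character values, and the number of complements that have to be avoided.

Section~\ref{sec:scott} contains the form of Scott's Lemma that we need and a
counting formula. Sections~\ref{sec:quasi} and~\ref{sec:prod} deal with
nonabelian chief factors. Theorem~\ref{thm:main} and Corollary~\ref{cor:comm}
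are proved in Section~\ref{sec:finite}, and Theorem~\ref{thm:ample} and
Corollary~\ref{cor:perfect} in Section~\ref{sec:gen}. The examples are in
Section~\ref{sec:ex}.

\section{Scott's Lemma and a Counting Formula}  \label{sec:scott}

All groups from now on are finite, $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. For a
permutation $g$ of $t$ points, $\ind(g)$ is $t$ minus the number of cycles of
$g$. Part (a) of the first lemma is the surjectivity statement on which the
proof of Scott's inequality in \cite{Sc} rests. Parts (b) and (c) are its
familiar numerical companions.

\begin{lem}   \label{lem:scott}
 Let $G=\langle g_1,\ldots,g_n\rangle$.
 \begin{enumerate}[\rm(a)]
  \item If $A$ is an abelian normal subgroup, then
   $g_1^A\cdots g_n^A=g_1\cdots g_n[A,G]$. In particular
   $|[A,G]|\le\prod_k\|g_k\|_A$.
  \item If $W$ is a noncentral chief factor, then $\prod_k\|g_k\|_W\ge|W|$.
  \item If $G$ acts transitively on $t$ points, then
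   $\sum_k\ind(g_k)\ge t-1$.
 \end{enumerate}
\end{lem}

\begin{proof}
In (a), $[A,g]$ is a subgroup and $g^A=g[A,g]$. For $B\le A$ we have
$B^g[A,g]=B[A,g]$. Induction on $n$ gives
$g_1^A\cdots g_n^A=g_1\cdots g_n\prod_k[A,g_k]$, and the last product is
$[A,G]$. Part (b) holds because $\bigcap_kC_W(g_k)=1$. For (c), note that $g_k$
is a product of $\ind(g_k)$ transpositions, and that all these transpositions
together are the edges of a connected graph.
\end{proof}

Let $N$ be a normal subgroup of $G$ and let $\theta\in\Irr(N)$ be afforded by a
unitary representation $D$. If $u\in G$ fixes $\theta$, there is a unitary
matrix $U$, unique up to a scalar, with $D(uxu^{-1})=UD(x)U^{-1}$ for all
$x\in N$. Put
$$\rho_\theta(u)=|\tr U|/\theta(1)\le1.$$
For any $u\in G$ let $a(u)=|N|^{-1}\sum_{x\in N}x^{-1}uxu^{-1}\in\CC N$. By
Schur's Lemma,
\begin{equation}   \label{eq:schur}
 D(a(u))=\begin{cases}
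  \theta(1)^{-1}(\tr U)\,U^{-1}& \text{if $u$ fixes $\theta$},\\
  0& \text{otherwise}.\end{cases}
\end{equation}

The next lemma is a relative form of Frobenius' formula for products of
classes. Turaev \cite{Tu} has a formula of the same kind for closed surfaces.

\begin{lem}   \label{lem:count}
 Let $u_1,\ldots,u_n\in G$ and $h\in u_1\cdots u_nN$. Choose
 $x_1,\ldots,x_n\in N$ independently and uniformly at random. Then
 $$\Big|\,|N|\Pr(u_1^{x_1}\cdots u_n^{x_n}=h)-1\Big|\ \le\
   \sum_\theta\theta(1)^2\prod_{k=1}^n\rho_\theta(u_k),$$
 where $\theta$ runs over the nontrivial irreducible characters of $N$ fixed by
 all the $u_k$.
\end{lem}

\begin{proof}
Put $w_k=u_1\cdots u_k$, with $w_0=1$. The average of the $N$-conjugates of
$u_k$ in $\CC G$ is $a(u_k)u_k$. So the probability is the coefficient of $1$
in
$$z=\prod_{k=1}^n\big(w_{k-1}a(u_k)w_{k-1}^{-1}\big)\cdot w_nh^{-1}\in\CC N,$$
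which equals $|N|^{-1}\sum_{\theta\in\Irr(N)}\theta(1)\theta(z)$. The trivial
character contributes $1$ to this sum. Suppose that $\theta$ is moved by some
$u_k$, and take the least such $k$. Then $w_{k-1}$ fixes $\theta$, so $D$ kills
the $k$th factor of $z$ by \eqref{eq:schur}. If $\theta$ is fixed by all the
$u_k$, then \eqref{eq:schur} shows that $D(z)$ is $\prod_k\rho_\theta(u_k)$
times a unitary matrix.
\end{proof}

\begin{lem}   \label{lem:tensor}
 In Lemma~\ref{lem:count}, suppose that $N$ is the product of pairwise
 commuting subgroups $R_1,\ldots,R_t$ which are permuted transitively by
 $\langle u_1,\ldots,u_n\rangle$. Put $I=\sum_k\ind(u_k)$ for this action. Then
 the sum over $\theta$ is at most
 $$\sum_{1\ne\varphi\in\Irr(R_1)}\varphi(1)^{2t-I}.$$
\end{lem}

\begin{proof}
On $R_1\times\cdots\times R_t$ we have $D=D_1\otimes\cdots\otimes D_t$ with
$D_i$ irreducible. As $\theta$ is invariant, all $D_i$ are conjugate to $D_1$.
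So $\theta$ is determined by the character $\varphi\ne1$ of $D_1$, and
$\theta(1)=\varphi(1)^t$. For $U$ we may take the tensor product of unitary
intertwiners between the spaces of the $D_i$, which permutes the factors as
$u_k$ does. Its trace is a product, over the cycles of $u_k$, of traces of
unitary matrices of size $\varphi(1)$. Hence
$\rho_\theta(u_k)\le\varphi(1)^{-\ind(u_k)}$.
\end{proof}

\section{Quasi-simple Groups}  \label{sec:quasi}

We first list the estimates that we take from the literature. Here $L$ is a
quasi-simple group, $S=L/Z(L)$, and $k(S)$ is the number of classes of $S$.
Logarithms are natural. There are absolute constants $b\ge2$ and
$0<\gamma\le1$ for which the following hold.
\begin{enumerate}[\rm(F1)]
 \item $\sum_{\chi\in\Irr(L)}\chi(1)^{-2}\le b$ \cite[Thm.~1.1]{LS05}. Hence
  $\sum_{\chi\ne1}\chi(1)^{-s}\le b\,2^{2-s}$ for $s\ge2$.
 \item $k(S)\le|S|^{1/2}$ \cite{FG}, and $|Z(L)|\le|S|$ by the list of Schur
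  multipliers.
 \item If $X_1,\ldots,X_n$ are normal subsets of $S$ with
  $\prod_k|X_k|\ge|S|^b$, then $X_1\cdots X_n=S$ \cite{MP}.
 \item If $S$ is of Lie type, $\chi\in\Irr(L)$ and $g\in L$, then
  $|\chi(g)|\le\chi(1)^{1-\gamma\log|g^L|/\log|L|}$ \cite[Thm.~A]{LT}.
 \item If $S$ is of Lie type and $\ell$ is the least degree of a nontrivial
  irreducible character of $L$, then $k(S)\le b\ell$ and
  $\log|S|\le b(\log\ell)^2$.
 \item A finite group has at most $m^b$ core-free maximal subgroups of index
  $m$ \cite[Thm.~1.4]{LPS}.
\end{enumerate}
To see (F5), let $s$ be the rank of the ambient algebraic group and $q$ the
field parameter. Then $|S|\le q^{4s^2}$, $k(S)\le27.2\,q^s$ by \cite{FG}, and
$\ell/q^s$ is bounded away from $0$ by \cite{LaS}.

We need a version of (F3) that allows outer automorphisms and a center. For
related results on products of conjugates of arbitrary subsets, see
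\cite{Li}.

\begin{prop}   \label{prop:quasi}
 There is an absolute integer constant $c_1\ge2$ with the following property.
 Let $L$ be a quasi-simple normal subgroup of $G$ and $S=L/Z(L)$. If
 $u_1,\ldots,u_n\in G$ satisfy $\prod_k\|u_k\|_S\ge|S|^{c_1}$, then
 $u_1^L\cdots u_n^L=u_1\cdots u_nL$.
\end{prop}

\begin{proof}
Let $B$ be a nonempty proper subset of a coset of $L$ and let $\|u\|_S>1$. Then
$|Bu^L|>|B|$. For otherwise $B$ is stable under right multiplication by the
elements $u^xu^{-1}$ with $x\in L$, and these generate a noncentral normal
subgroup of $L$, which must be $L$. At least $c_1$ of the $u_k$ satisfy
$\|u_k\|_S>1$, so the result holds if $|L|\le c_1$. Hence we may assume that
$|S|$ exceeds any given constant.

Let $S=\fA_m$ with $m\ge8$, so that $|Z(L)|\le2$ and $\Aut(S)=\fS_m$. Consider
a segment with $\prod\|u_k\|_S\ge|S|^{2b+1}$, and map its classes $u_k^L$ to
$\fS_m$. The images have sizes $\|u_k\|_S$. They commute as sets, because the
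$\fA_m$-class of an odd permutation is an $\fS_m$-class. Multiply the odd
classes in pairs, setting aside at most one of them. Together with the even
classes, this gives normal subsets of $S$ whose sizes have product at least
$|S|^b$. By (F3), the product of the classes $u_k^L$ in the segment has at least
$|S|\ge|L|/2$ elements. If $c_1\ge4b+6$, the sequence contains two such segments
with a term satisfying $\|u_k\|_S>1$ between them. By the first paragraph, the
whole product is then a product of two subsets of cosets of $L$ whose sizes add
up to more than $|L|$. So it is a full coset.

Now let $S$ be of Lie type. By (F5) we may assume that $\ell$ is large. Every
proper subgroup of $S$ has index greater than $\ell$. Therefore, for
$\nu\ge1$, at most $b\nu^2$ elements of $S$ lie in classes of size at most
$\nu$: there is only one if $\nu\le\ell$, and there are at most
$k(S)\nu\le b\ell\nu$ in any case.

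Let $1\ne\chi\in\Irr(L)$ be fixed by $u\in G$, and put $m=\|u\|_S$. We claim
that
\begin{equation}   \label{eq:twisted}
 \rho_\chi(u)^2\le\eta,\qquad\text{where }\
 \eta=\chi(1)^{-\gamma\log m/(16\log|S|)}.
\end{equation}
We may assume that $m>1$, and so $m>\ell$. Taking traces in \eqref{eq:schur}
shows that $\rho_\chi(u)^2$ is the average of $\chi([x,u^{-1}])/\chi(1)$ over
$x\in L$. The image of $[x,u^{-1}]$ in $S$ is uniformly distributed on a set of
size $m$. So the probability that its class has size at most $m^{1/4}$ is at
most $bm^{-1/2}$. Since $|L|\le|S|^2$, (F4) gives
$$\rho_\chi(u)^2\le\eta^2+bm^{-1/2}.$$
By (F5), $\eta\le\eta_0:=\exp(-\gamma/(16b))<1$. Also $\eta\ge m^{-1/4}$, as
$\chi(1)\le|S|$. Thus $\rho_\chi(u)^2\le(\eta_0+b\ell^{-1/4})\eta\le\eta$ for
large $\ell$, as claimed.

By \eqref{eq:twisted}, the sum in Lemma~\ref{lem:count} for $N=L$ is at most
$\sum_{\chi\ne1}\chi(1)^{2-\gamma c_1/32}$. By (F1) this is less than $1$ if
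$c_1$ is large enough, and then every element of the coset occurs.
\end{proof}

\section{Products of Simple Groups}  \label{sec:prod}

In this section $W=S_1\times\cdots\times S_t$ is a chief factor of $G$, where
$t\ge2$ and each $S_i$ is isomorphic to the nonabelian simple group $S$. The
index $\ind(g)$ refers to the action on the $t$ factors. We start with
estimates of a standard type for actions of product and diagonal type.

\begin{lem}   \label{lem:fpr}
 Suppose that $W$ is a minimal normal subgroup of $G$. Let $M$ be a maximal
 subgroup of index $m$ not containing $W$, and let $\fpr(g)$ be the proportion
 of cosets of $M$ fixed by $g$. One of the following holds:
 \begin{enumerate}[\rm(i)]
  \item $M\cap W=M_1\times\cdots\times M_t$ with $M_i<S_i$ of index
   $\mu=m^{1/t}$, and $\fpr(g)\le\mu^{-\ind(g)}$ for all $g\in G$;
  \item $|S|^{t/2}\le m\le|S|^t$, and $\fpr(g)\le|S|^{-\ind(g)/4}$ for all
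   $g\in G$.
 \end{enumerate}
\end{lem}

\begin{proof}
We may assume that $g\in M$. The action of $g$ is then its action by
conjugation on the cosets of $M\cap W$ in $W$. The projections $M_i$ of
$M\cap W$ to the $S_i$ are permuted transitively by $M$. If they are proper,
then $M\cap W=\prod M_i$ by maximality. A fixed point of $g$ on $\prod S_i/M_i$
is determined by one coordinate in each cycle, which gives (i).

Otherwise $M\cap W$ is a subdirect product. So the factors fall into blocks $B$
of a common size $k\ge2$, permuted by $M$, and $M\cap W$ is the product of full
diagonal subgroups $\Delta_B$ of the groups $W_B=\prod_{i\in B}S_i$. Hence
$m=|S|^{t-t/k}$. Moreover $\fpr(g)$ is a product of one ratio for each cycle of
$g$ on the blocks.

A cycle of length $l\ge2$ contributes at most $kl$ to $\ind(g)$, and its ratio
is at most $|S|^{-(k-1)(l-1)}\le|S|^{-kl/4}$. It remains to consider a block
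$B$ that is fixed by $g$ and contributes $e\ge1$ to $\ind(g)$. A coset
$x\Delta_B$ is fixed if and only if $x^{-1}x^g\in\Delta_B$. So at most
$|C_{W_B}(g)|\le|S|^{k-e}$ of the $|S|^{k-1}$ cosets are fixed, which suffices
if $e\ge2$.

If $e=1$ and $k\ge3$, then $g$ normalizes a factor in $B$. The product of the
other factors is a $g$-invariant transversal to $\Delta_B$, and so the ratio is
at most $|S|^{-1}$.

Finally let $e=1$ and $k=2$. The cosets can be identified with the elements
$s\in S$ so that $g$ acts by $s\mapsto(s^\alpha)^{-1}$ for some
$\alpha\in\Aut(S)$. The number of fixed points is
$$\sum_{\chi\in\Irr(S)}\chi(1)\cdot\frac1{|S|}\sum_{s\in S}\chi(ss^\alpha).$$
If $D$ is a unitary representation affording $\chi$, the inner average is the
trace of the flip of the two tensor factors composed with the orthogonal
projection onto the fixed space of $D\otimes D^\alpha$. That projection has
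rank at most $1$, so the average has absolute value at most $1$. By (F2) the
number of fixed points is at most $(k(S)|S|)^{1/2}\le|S|^{3/4}$.
\end{proof}

\begin{prop}   \label{prop:prod}
 There is an absolute integer constant $c_2\ge3$ with the following property.
 Let $W=N/Z$, where $N$ is a perfect normal subgroup of $G$ and $Z\le Z(G)$.
 Suppose that $u_1,\ldots,u_n$ generate $G$ modulo $N$ and that
 $I=\sum_k\ind(u_k)\ge c_2t$. Let $v_k\in u_k^N$ be independent and uniformly
 distributed. Let $E$ be the event that all $v_k$ lie in a common maximal
 subgroup $M$ of $G$ with $Z<M\cap N<N$. Then for every
 $h\in u_1\cdots u_nN$,
 $$\Pr(v_1\cdots v_n=h)\ge\frac3{4|N|}\quad\text{and}\quad
   \Pr(E\text{ and }v_1\cdots v_n=h)\le\frac1{4|N|}.$$
 In particular $\Pr(E)\le1/4$.
\end{prop}

\begin{proof}
The group $N$ is the central product of its components $L_1,\ldots,L_t$. Their
centers are conjugate, central in $G$, and generate $Z$. So they all equal $Z$,
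and (F2) gives
\begin{equation}   \label{eq:order}
 |N|\le|S|^{t+1}\le|W|^{3/2}.
\end{equation}
The first inequality of the proposition follows for large $c_2$ from
Lemmas~\ref{lem:count} and~\ref{lem:tensor} and (F1).

Fix $M$ as in the statement, of index $m$. Let $p_M$ be the probability that
all $v_k$ lie in $M$ and have product $h$. Since $N$ is transitive on the
cosets of $M$, we have $\Pr(v_k\in M)=\fpr(u_k)$. We apply Lemma~\ref{lem:fpr}
to $G/Z$ and show that
\begin{equation}   \label{eq:pM}
 p_M\le b\,m^{3-c_2/4}/|N|.
\end{equation}
In case (ii), $p_M\le|S|^{-I/4}\le m^{-c_2/4}$, while $|N|\le m^3$ by
\eqref{eq:order}.

In case (i), $M\cap N=R_1\cdots R_t$, where $Z<R_i<L_i$ and $|L_i:R_i|=\mu$.
The probability that all $v_k$ lie in $M$ is at most $\mu^{-I}\le m^{-c_2}$.
Condition on this event and on the $(M\cap N)$-classes of the $v_k$. The $v_k$
are then independent and uniformly distributed on these classes, and any
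representatives permute the $R_i$ as the $u_k$ permute the $S_i$. By
Lemmas~\ref{lem:count} and~\ref{lem:tensor}, applied in $M$, the conditional
probability that the product is $h$ is at most
$$\frac m{|N|}\sum_{\varphi\in\Irr(R_1)}\varphi(1)^{-2}.$$
For each $\varphi$ choose $\chi\in\Irr(L_1)$ above it. Then
$\varphi(1)\ge\chi(1)/\mu$, and therefore each $\chi$ is chosen at most $\mu$
times. By (F1) the last sum is at most $b\mu^3\le bm^2$. This proves
\eqref{eq:pM}.

In the primitive action on the cosets of $M$, the group $W$ is faithful,
transitive and not regular. So $C_G(W)$ cannot be transitive, and hence acts
trivially. It follows that every $M$ under consideration has core $C_G(W)$. By
(F6) and \eqref{eq:pM},
$$|N|\sum_Mp_M\le b\sum_{m\ge2}m^{b+3-c_2/4},$$
which is at most $1/4$ for large $c_2$. Summing over $h$ gives the last
assertion.
\end{proof}

\section{Finite Groups}  \label{sec:finite}

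We now turn to Theorem~\ref{thm:main}. The main step is the following result,
in which generation is carried along for the sake of the induction. Note that
every solvable normal subgroup of $G$ lies in $G_0$.

\begin{thm}   \label{thm:lift}
 Let $K\le G_0$ be a normal subgroup of $G$. Suppose that $g_1,\ldots,g_n$ can
 be cut into $f$ segments each of which generates $G$, where $f\ge4$, and
 $f\ge2c_2$ if $K$ is not solvable. Then for every $h\in g_1\cdots g_n[K,G]$
 there are $v_k\in g_k^K$ with
 $$v_1\cdots v_n=h\qquad\text{and}\qquad\langle v_1,\ldots,v_n\rangle=G.$$
\end{thm}

\begin{proof}
We use induction on $|G|$, and we may assume that $[K,G]\ne1$. Let $N\le K$ be
minimal among the noncentral normal subgroups of $G$, and put $Z=N\cap Z(G)$.
Every normal subgroup of $G$ properly contained in $N$ lies in $Z$, so $W=N/Z$
is a chief factor.

The hypotheses pass to quotients. So if $1\ne J\le[N,G]$ is normal in $G$,
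there are $u_k\in g_k^K$ which generate $G$ modulo $J$ and have product in
$hJ$. We call such a tuple a \emph{solution modulo $J$}. Recall that
$G'\cap Z(G)$ is contained in the Frattini subgroup $\Phi(G)$.

Suppose first that $W$ is central. Then $N$ is abelian and
$J=[N,G]\le\Phi(G)$. A solution modulo $J$ generates $G$. By
Lemma~\ref{lem:scott}(a), its terms can be conjugated by elements of $N$ so
that the product becomes $h$. This does not change the terms modulo $J$, so
they still generate.

From now on $W$ is noncentral. Then $[N,G]\not\le Z$, so $N=[N,G]$ and
$Z\le\Phi(G)$. Among the $f$ segments choose one, with index set $B$, for which
$$\delta=\prod_{k\in B}\|g_k\|_W$$
is least. By Lemma~\ref{lem:scott}(b),
\begin{equation}   \label{eq:delta}
 \delta\ge|W|\qquad\text{and}\qquad\prod_{k=1}^n\|g_k\|_W\ge\delta^f.
\end{equation}

Let $(u_k)$ be a solution modulo $N$, and let $v_k\in u_k^N$ be independent and
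uniformly distributed. If the $v_k$ do not generate $G$, they lie in a maximal
subgroup $M$, and $Z\le M$ and $MN=G$. Let $E_0$ be the event that this happens
for some $M$ with $M\cap N=Z$. We claim that
\begin{equation}   \label{eq:compl}
 \Pr(E_0)\le\delta^{1-f}\le\delta^{-3}.
\end{equation}
Fix such an $M$. As $M/Z$ contains exactly one element of each coset of $W$,
we have $\Pr(v_k\in M)\le1/\|g_k\|_W$. So $M$ contains all the $v_k$ with
probability at most $\delta^{-f}$. If this probability is not zero, then $M$
contains a $G$-conjugate of each $g_k$. Since $G=NM$, it then contains an
$N$-conjugate of each $g_k$. Those with $k\in B$ generate $G$ modulo $N$, so
their images generate $M/Z$. There are at most $\delta$ choices for these
images, and hence for $M$. This proves \eqref{eq:compl}.

\smallskip
\emph{Case 1: $W$ is abelian.} Here every maximal subgroup $M$ with $MN=G$
satisfies $M\cap N=Z$. Put
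$$Z_k=\{[x,g_k]\mid x\in N,\ xZ\in C_W(g_k)\}.$$
This is a subgroup of $Z$, and $uZ_k\subseteq u^N$ for every conjugate $u$ of
$g_k$. If $J=Z_1\cdots Z_n\ne1$, take a solution modulo $J$ and multiply its
terms by suitable elements of the $Z_k$ to make the product equal to $h$. As
$J\le\Phi(G)$, the resulting tuple generates $G$.

So assume that all $Z_k$ are trivial. Then $\|g_k\|_N=\|g_k\|_W$ for all $k$,
just as for elements of order prime to $|N|$. Apply Lemma~\ref{lem:scott}(a) to
$N/N'$ and the segment $B$. Since $N=[N,G]$, we get $|N:N'|\le\delta$.

Next, $N'\le Z$, and a character $\psi$ of $N'$ is determined by the
$G$-invariant alternating pairing $\psi([\,\cdot\,,\cdot\,])$ on $W$. Fix
$1\ne w\in W$. The conjugates of $w$ generate $W$, so the pairing is determined
by $\psi([w,\cdot\,])$, which is a character of $W/\langle w\rangle$. Hence
$|N'|\le|W|/2$, and
$$|N|\le\delta^2/2.$$

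Let $1\ne\theta\in\Irr(N)$ be fixed by all the $u_k$, hence by $G$, and let $D$
afford $\theta$. As $N=[N,G]$, $\theta$ is not linear. The elements of $N$
acting as scalars therefore form a proper subgroup of $N$, which is normal in
$G$ and so equals $Z$. Since $N/Z$ is abelian, $\theta(1)^2=|W|$ by
\cite[Thm.~2.31]{Is}. Thus the matrices $D(x)$, for $x$ in a transversal to $Z$,
form a basis of the full matrix algebra. Conjugation by the matrix $U$ attached
to $u_k$ permutes this basis, up to scalars of absolute value $1$, as $u_k$
permutes $W$. Taking its trace gives $|\tr U|^2\le|C_W(u_k)|$, that is,
$$\rho_\theta(u_k)\le\|g_k\|_W^{-1/2}.$$
By \eqref{eq:delta}, the sum in Lemma~\ref{lem:count} is at most
$|N|\delta^{-f/2}\le1/2$. Therefore
$$\Pr(v_1\cdots v_n=h)\ge\frac1{2|N|}\ge\delta^{-2}>\Pr(E_0),$$
and some tuple $(v_k)$ has product $h$ and generates $G$.

\smallskip
\emph{Case 2: $W$ is nonabelian.} Then $N$ is perfect, by minimality. Since
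$K\le G_0$, the number $t$ of simple factors of $W$ is at least $2$. By
Lemma~\ref{lem:scott}(c), applied to each segment,
$$\sum_k\ind(u_k)=\sum_k\ind(g_k)\ge f(t-1)\ge c_2t.$$
By \eqref{eq:order}, \eqref{eq:delta} and \eqref{eq:compl} we have
$\Pr(E_0)\le|W|^{-3}\le1/(4|N|)$. Proposition~\ref{prop:prod} now shows that,
with probability at least $1/(4|N|)$, the product is $h$ and neither $E$ nor
$E_0$ occurs. Such a tuple generates $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The left hand side is clearly contained in the right hand side. For solvable
$H$, equality follows from Theorem~\ref{thm:lift}.

In general let $H_1$ be the last term of the derived series of $H$, and put
$K=H_1\cap G_0$ and $J=[K,G]$. Outer automorphism groups of simple groups are
solvable. So on each nonabelian simple chief factor of $G$, the perfect group
$H_1$ induces either the trivial group or the group of inner automorphisms.
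Hence $H_1/K$ is a direct product of nonabelian simple groups, each normal in
$G/K$. As $K/J$ is central and $H_1$ is perfect, $H_1/J$ is a product of
quasi-simple normal subgroups of $G/J$.

Put $c=4+c_1+2c_2$. Divide the sequence into three consecutive parts, made up
of $4$, $c_1$ and $2c_2$ generating segments. Let $w_i$ be the product of the
terms of the $i$th part and $P_i$ the product of their $H$-classes.
Theorem~\ref{thm:lift}, applied to $H/H_1$ and to $K$, gives
$$P_1H_1=w_1[H,G]\qquad\text{and}\qquad P_3\supseteq w_3J.$$
By Lemma~\ref{lem:scott}(b), the second part satisfies the hypothesis of
Proposition~\ref{prop:quasi} for each component of $H_1/J$. This remains true
when its terms are conjugated. Treating the components one after another, we
obtain $P_2J\supseteq w_2H_1$. Therefore
$$P_1P_2P_3\supseteq P_1P_2Jw_3\supseteq P_1H_1w_2w_3=w_1w_2w_3[H,G].\qedhere$$
\end{proof}

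\begin{proof}[Proof of Corollary~\ref{cor:comm}]
Let $z_1,\ldots,z_n$ be the sequence $y_1,\ldots,y_r$ repeated $f$ times. Put
$w_k=z_1\cdots z_k$ and $g_k=w_{k-1}z_k^{-1}w_{k-1}^{-1}$. Since
$[H,z]=(z^{-1})^Hz$, we have
\begin{equation}   \label{eq:rewrite}
 \big([H,y_1]\cdots[H,y_r]\big)^{*f}=g_1^H\cdots g_n^H\,w_n
 \qquad\text{and}\qquad g_1\cdots g_nw_n=1.
\end{equation}
The segment $g_1,\ldots,g_r$ generates $\langle y_1,\ldots,y_r\rangle$. So does
each subsequent segment of length $r$, being conjugate to the first by a power
of $w_r$. Now take $f=c$ and apply Theorem~\ref{thm:main}.
\end{proof}

\section{Fixed Spaces and Generation}  \label{sec:gen}

An ample sequence need not generate. We first show that it nevertheless
satisfies the inequalities of Lemma~\ref{lem:scott} up to a constant factor.
The argument is adapted from that of \cite[Thm.~2.1]{NS12}. We sum over the
sequence instead of selecting one term, and we use
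Proposition~\ref{prop:quasi} for normal components.

\begin{prop}   \label{prop:fixed}
 Let $y_1,\ldots,y_r$ be ample in $G$, and put $\epsilon=1/(4c_1)$.
 \begin{enumerate}[\rm(a)]
  \item If $G$ acts transitively on $t\ge2$ points, then
   $\sum_i\ind(y_i)\ge\epsilon t$.
  \item If $V$ is a nontrivial irreducible $\FF_pG$-module, then
   $\sum_i\dim[V,y_i]\ge\epsilon\dim V$.
 \end{enumerate}
\end{prop}

\begin{proof}
By the definition of ampleness, no maximal normal subgroup contains all the
$y_i$. So their normal closure is $G$. Proposition~\ref{prop:quasi}, applied to
$c_1$ copies of the sequence, also shows:
\begin{enumerate}
 \item[$(*)$] every element of a quasi-simple normal subgroup of $G$ is a
  product of conjugates of the $y_i^{\pm1}$, with $2c_1$ factors for each $i$.
\end{enumerate}
Both statements hold in every quotient of $G$ as well.

(a) Let $\sigma(y)$ be the proportion of points moved by $y$. As
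$\ind(y)\ge\sigma(y)t/2$, it suffices to show that
$\sum_i\sigma(y_i)\ge1/(2c_1)$. Passing to a system of blocks does not increase
$\sigma$, so we may assume that $G$ is primitive and faithful. Let $W$ be a
minimal normal subgroup. If $W$ is abelian, then $\sigma(y)\ge1/2$ for all
$y\ne1$. If $W$ is nonabelian and not simple, then some $y_i$ moves a simple
factor, and $\sigma(y_i)\ge1/2$ by Lemma~\ref{lem:fpr}. If $W$ is nonabelian
simple, apply $(*)$ to an element of the transitive group $W$ that has no fixed
points.

(b) We may assume that $V$ is faithful. The function $\rk(g)=\dim[V,g]$ is
subadditive, and invariant under conjugation and inversion. If $G$ permutes the
summands of a decomposition $V=V_1\oplus\cdots\oplus V_t$ with $t\ge2$, then
$\rk(y)\ge\ind(y)\dim V_1$, and (a) applies. So we may assume that every normal
subgroup acts homogeneously. In particular, every nontrivial element of an
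abelian normal subgroup has rank $\dim V$. This settles the case that $G$ is
abelian.

Otherwise let $N$ be a minimal noncentral normal subgroup, and put
$W=N/(N\cap Z(G))$. Suppose that $W$ is abelian. Choose $i$ and $x\in N$ with
$u=[x,y_i]\ne1$. Either $u$ or some $[u,x']$ with $x'\in N$ is a nontrivial
element of $Z(N)$. Hence $\dim V\le4\rk(y_i)$.

Suppose that $W$ is nonabelian. By homogeneity, $[V,L]=V$ for each component
$L$ of $N$. Simple groups are $2$-generated and all their elements are
commutators \cite{LOST}, so $L$ is generated by two commutators $s_1,s_2$ of its
elements. Then $\dim V\le\rk(s_1)+\rk(s_2)$. If $L=N$, then $(*)$ gives
$\dim V\le4c_1\sum_i\rk(y_i)$. If not, we can choose $L$ and $i$ with
$L^{y_i}\ne L$. Then $[x^{-1},x']=[[x,y_i],x']$ for all $x,x'\in L$, and so
$\dim V\le8\rk(y_i)$. Since $c_1\ge2$, the proof is complete.
\end{proof}

\begin{prop}   \label{prop:gen}
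 There is an absolute integer constant $c_3$ with the following property. Let
 $G$ be a $d$-generator group and $H$ a normal subgroup. Suppose that
 $g_1,\ldots,g_n$ generate $G$ modulo $H$ and can be cut into $f\ge c_3d$ ample
 segments. Then there are $v_k\in g_k^H$ which generate $G$.
\end{prop}

\begin{proof}
Choose $c_3$ so large that $f\ge c_3d$ implies
$\epsilon f\ge\max\{d+1,c_2\}$ and $f>d+2c_1$. We use induction on $|G|$, and we
may assume that $H\ne1$. Let $W\le H$ be a minimal normal subgroup of $G$, and
choose $u_k\in g_k^H$ generating $G$ modulo $W$. The segments of $(u_k)$ are
still ample. If $W$ is central, then $\langle u_1,\ldots,u_n\rangle$ contains
$G'$ and so equals $G$.

Let $W$ be noncentral. A complement to $W$ is determined by its elements in $d$
cosets generating $G/W$, so there are at most $|W|^d$ complements. A uniformly
random $v_k\in u_k^W$ lies in a given complement with probability at most
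$1/\|u_k\|_W$.

If $W$ is abelian, then $\prod_k\|u_k\|_W\ge|W|^{\epsilon f}$ by
Proposition~\ref{prop:fixed}(b). Independent random $v_k\in u_k^W$ generate
either $G$ or a complement, and the latter has probability at most
$|W|^{d-\epsilon f}<1$.

Let $W\cong S^t$ be nonabelian with $t\ge2$. Then
$\sum_k\ind(u_k)\ge\epsilon ft$ by Proposition~\ref{prop:fixed}(a), and
$\|u_k\|_W\ge|S|^{\ind(u_k)}$. By Proposition~\ref{prop:prod} with $Z=1$, the
$v_k$ fail to generate with probability at most $1/4+|W|^{d-\epsilon f}<1$.

Finally let $W$ be nonabelian simple. Let $w_1$ be the product of the terms in
the first $c_1$ segments, and $w_2$ the product of those in the next $c_1$. By
Proposition~\ref{prop:quasi}, conjugating these terms by elements of $W$ allows
us to replace $w_1$ and $w_2$ by arbitrary elements of $w_1W$ and $w_2W$. An
almost simple group that is $2$-generated modulo its socle is $2$-generated
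\cite{DL}, and by Gasch\"utz's Lemma \cite{Ga} the generators can then be taken
in any two cosets that generate the quotient. So we can arrange that
$\langle w_1,w_2\rangle$ induces all inner automorphisms on $W$. Keep these
$2c_1$ segments fixed and choose the remaining $v_k\in u_k^W$ at random. The
group generated by the whole tuple meets $W$ in a normal subgroup of $W$, so it
is $G$ or a complement. By ampleness, the latter has probability at most
$|W|^{d-(f-2c_1)}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
Put $c'=cc_3$. Part (a) follows from Proposition~\ref{prop:gen}.

Let $g_1,\ldots,g_n$ be any sequence made up of $f\ge c'd$ ample segments, each
generating $G$ modulo $H$. Divide it into $c$ consecutive parts with at least
$c_3d$ segments each. By Proposition~\ref{prop:gen}, we can replace the $g_k$
by $H$-conjugates so that each part generates $G$. This changes neither the
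classes $g_k^H$ nor the coset $g_1\cdots g_n[H,G]$. So Theorem~\ref{thm:main}
gives $g_1^H\cdots g_n^H=g_1\cdots g_n[H,G]$.

For $f$ copies of $y_1,\ldots,y_r$ this is (b). For the sequence in
\eqref{eq:rewrite} it gives (c), because each segment there generates
$\langle y_1,\ldots,y_r\rangle$ and consists of conjugates of
$y_1^{-1},\ldots,y_r^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perfect}]
Take $c''=2c'$, and note that $X^{*k}=G$ implies $X^{*(k+1)}=G$. Part (a) is
Theorem~\ref{thm:main} with $H=G$.

If $S$ is a nonabelian simple chief factor of the perfect group $G$, then
$G/C_G(S)\cong S$, and $\|g\|_S$ is the size of the class of $g$ in this
quotient. So for $g\in C$, the sequence of $\lceil\lambda\rceil\le2\lambda$
copies of $g$ is ample. Now (b) follows from Theorem~\ref{thm:ample}(b).

By \cite[Thm.~1.8]{GM}, each simple quotient $S$ is generated by two conjugates
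of a $p'$-element $g_S$. Lemma~\ref{lem:scott}(b) shows that the class of $g_S$
has size at least $|S|^{1/2}$. The group $G$ maps onto the direct product of
its simple quotients, and the tuple $(g_S)$ lifts to a $p'$-element of $G$. Its
class generates $G$ and has $\lambda\le2$, so (c) follows from (b).
\end{proof}

\section{Examples}  \label{sec:ex}

The first example shows that Theorem~\ref{thm:ample} is best possible up to the
constant, already for solvable groups and under the hypotheses of (A) and~(C).

\begin{example}   \label{ex:solv}
Let $d\ge2$ and let $P$ be the relatively free group on $d-1$ generators in the
variety of groups of exponent $3$ and class at most $2$. Then
$|P|=3^{d(d-1)/2}$. Let $y$ be the automorphism inverting each generator, and
put $G=P\langle y\rangle$ and $H=P$. This is a $d$-generator group with
$G_0=G$ and $G'=[H,G]=P$, and $Y=\{y\}$ is symmetric. The quotient $G/P'$ needs
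$d$ generators, so $f_0\ge d$. The set $[H,y]$ has $|P:P'|=3^{d-1}$ elements,
so $f_2\ge d/2$.
\end{example}

The second shows that the factors $d$ and $\lambda$ in
Corollary~\ref{cor:perfect}(b) have to be multiplied.

\begin{example}   \label{ex:perf}
Let $d,m\ge3$ and $e=(d-2)m$. Let $G$ be the group of block upper triangular
matrices over $\FF_2$ with diagonal blocks $I_e,A,I_e$, where
$A\in S=\operatorname{SL}_m(2)$. Then $G=P\rtimes S$, where $P'$ is the corner
block, of order $2^{e^2}$, and $P/P'\cong V^e\oplus(V^*)^e$ for the natural
module $V$. So $G$ is perfect and $S$ is its only simple quotient. The module
$V^m\oplus(V^*)^m$ is cyclic, so $G$ is generated by $d$ elements.

Let $C$ be the class in $G$ of a transvection $g\in S$. Since
$2^{2m-2}\le|g^S|\le2^{2m}$, we have $m/4\le\lambda\le m$. Also
$\|g\|_P=2^{2e}$, so $|C|\le2^{2m+2e}\le2^{4e}$. As $|G|\ge2^{e^2}$, the
equality $C^{*k}=G$ forces $k\ge e/4\ge(d-2)\lambda/4$.
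\end{example}

\end{document}
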